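\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\iu}{\mathrm{i}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\EE{\mathcal{E}}
\def\BB{\mathcal{B}}
\def\GG{\mathcal{G}}
\def\YY{\mathcal{Y}}
\def\VV{\mathbf{V}}
\def\e{\varepsilon}
\def\tran{\mathsf{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Certification with single-qubit measurements]{A nearly linear lower bound for state certification with single-qubit measurements}
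\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that some pure states of $n$ qubits cannot be certified to infidelity $\e$ by adaptive single-qubit measurements with fewer than $n^{1-o(1)}/\e$ copies. Gupta, He and O'Donnell showed that $O(n/\e)$ copies always suffice and asked whether the dependence on $n$ is necessary. Our bound shows that it is, up to a factor $n^{o(1)}$. As an application, the worst-case spectral gap of verification by single-qubit measurements is $n^{-1+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Certification is the task of checking that a device prepares a prescribed pure state $\psi\in(\C^2)^{\otimes n}$. We receive $T$ copies of the state $\rho$ that the device actually prepares. A test {\em certifies $\psi$ to accuracy $\e$} if it accepts with probability at least $2/3$ when $\rho=\psi\psi^*$, and with probability at most $1/3$ when $\ip{\psi}{\rho\psi}\le1-\e$. If we can project onto $\psi$, then $T\asymp1/\e$ copies are enough. But this projection can be as hard to implement as the preparation that we want to check.

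It is therefore natural to consider {\em local protocols}. At each step, such a protocol selects a qubit that has not been measured yet, in any of the copies, and measures it. The qubit and the measurement may depend on all earlier outcomes and on a random seed. We allow any single-qubit POVM with finitely many outcomes. Refining it if necessary, we always assume that its elements have rank one. Remarkably, local protocols can certify every state.

\begin{theorem}[Gupta, He and O'Donnell \cite{GHO}]\label{thm: GHO}
Every pure state of $n$ qubits can be certified to accuracy $\e$ by a local protocol that uses $O(n/\e)$ copies.
\end{theorem}

The first open problem in \cite{GHO} asks whether the factor $n$ is necessary. The lower bound given there, $\Omega(1/\e)$, is the best we have found in the literature for this model.

\subsection{New results}

We show that the exponent of $n$ in Theorem~\ref{thm: GHO} is optimal. In the statements below, $n$ exceeds a suitable absolute constant, and
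$$
\Lambda_n\coloneqq\exp\big(C\sqrt{\log n\,\log\log n}\big)=n^{o(1)},
$$
where $C$ is a sufficiently large absolute constant.

\begin{theorem}[Lower bound for local certification]\label{thm: main}
For every $\e\in(0,1/2]$ there is a pure state $\psi$ of $n$ qubits such that any local protocol certifying $\psi$ to accuracy $\e$ uses
$$
T\ge\frac{n}{\Lambda_n\,\e}
$$
copies. This holds even if the unknown state is promised to be pure.
\end{theorem}

The reason is that a large amount of information can be stored in a product state so that no local protocol can avoid reading it.

\begin{theorem}[Every local protocol reads the signal]\label{thm: ensemble}
There exist $D\ge n/\Lambda_n$ and a random pair $(\theta,\rho)$ with the following properties. The vector $\theta$ is standard normal in $\R^D$, and $\rho$ is a tensor product of $n$ qubit states with eigenvalues in $[1/4,3/4]$. For any local protocol run on one copy of $\rho$, the record $R$ of its first $\lceil n/2\rceil$ measurements satisfies
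\begin{equation}\label{eq: mmse}
\E\big|\theta-\E[\theta\mid R]\big|^2\le\Lambda_n.
\end{equation}
\end{theorem}

Here $|\cdot|$ is the Euclidean norm, so \eqref{eq: mmse} bounds the {\em total} error over $n^{1-o(1)}$ coordinates.

\begin{remark}[A final joint measurement]
The proof of Theorem~\ref{thm: main} allows a stronger tester. Once $\lceil n/2\rceil$ qubits of a copy have been measured one by one, the remaining qubits of that copy may be measured jointly in any way.
\end{remark}

\subsection{Related results}

Huang, Preskill and Soleimanifar \cite{HPS} showed that almost all states can be certified with polynomially many single-qubit measurements. Li and Zhu \cite{LZ} gave an adaptive protocol for all states, with numerical evidence that its cost is constant for random ones. For almost all states, a number of copies independent of $n$ was then achieved by Coladangelo, Li, Slote and Wu \cite{CLSW} with one measurement on $O(\log n)$ qubits per copy, and by Coladangelo, Li and Slote \cite{CLS} with single-qubit measurements only. By Theorem~\ref{thm: main}, these bounds cannot extend to all states.

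Earlier lower bounds restrict the protocol. Exponentially many copies may be needed if only a small fraction of each copy is measured adaptively \cite{GHO}. An exponential bound for measurements along the three Pauli axes is reported in \cite{Senge}. In \cite{CLSW}, a loss of order $n/r$ is proved for tests whose decision depends only on a final measurement of $r$ qubits. Theorem~\ref{thm: main} places no restriction on the axes, the order of the qubits or the decision rule.

\subsection{Application: the verification gap}

A {\em verification test} for $\psi$ is a local protocol on one copy that accepts $\psi$ with certainty. Its {\em spectral gap} is the largest $\nu$ such that every state $\rho$ is rejected with probability at least $\nu(1-\ip{\psi}{\rho\psi})$; see \cite{PLM,LZ}. Let $\nu(\psi)$ be the supremum of the gaps of all verification tests for $\psi$.

\begin{corollary}[The worst-case gap]\label{cor: gap}
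Over the pure states of $n$ qubits, $\inf_\psi\nu(\psi)=n^{-1+o(1)}$.
\end{corollary}

\subsection{Our approach}

Think of the target as a superposition of branches labelled by $\theta$. We corrupt it by multiplying each branch by $e^{\iu s\theta_i}$, where $i\le D$ is unknown to the tester. Once the measurements have revealed $\theta_i$, this factor is a global phase and can no longer be detected. The tester can protect any one coordinate, since two orthogonal pure states are locally distinguishable \cite{WSHV}. Theorem~\ref{thm: ensemble} says that it cannot protect more than about $\Lambda_n$ of them. A superposition that dephases under measurement also underlies the nonadaptive lower bound of \cite{GHO}.

To make the error in \eqref{eq: mmse} so small, we encode $\theta$ modulo a sequence of shrinking periods, as in analog coding \cite{VC}. A tester that reads the fine scales first might be able to keep two distant values of $\theta$ alive. We prevent this with a {\em time lock}. Scale $j$ is carried by oscillations of frequency $\omega_j$ in the density of an auxiliary vector. These oscillations are invisible until a prescribed number of qubits has been measured, whichever qubits they are. This resembles the smoothing of a lattice by Gaussian noise \cite{MR}.

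The analysis resembles a scheme in Vershynin's work on random tensors \cite{V}. There, the factors of a tensor are exposed one at a time. An exponential moment is bounded at each stage, but only on an event that controls the other stages, and the constants are tracked by a recursion. Our stages are the $J$ scales. Each stage loses only a power of $\log n$, while the precision improves by a factor $n^{1/J}$.

It remains to pass from one copy to many. The likelihood ratio is a product of $T$ factors, and telescoping it with the triangle inequality would give only the square root of our bound. As in \cite{V}, we treat the increments by a martingale argument on an event where the partial products stay bounded.

\subsection{Open problems}

We do not know whether the factor $\Lambda_n$ can be removed. Our target is obtained by a random construction. Is there an efficiently preparable one? It would also be interesting to allow measurements on pairs of qubits, or repeated weak measurements of the same qubit. Our proof covers neither.

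\subsection{The rest of the paper}

Section~\ref{s: prelims} fixes the parameters and collects facts about log-concave measures and Gaussian matrices. In Section~\ref{s: lock} we construct the ensemble and establish the time lock. Theorem~\ref{thm: ensemble} is proved in Section~\ref{s: ensemble}, Theorem~\ref{thm: main} in Section~\ref{s: main}, and Corollary~\ref{cor: gap} in Section~\ref{s: applications}.

\section{Preliminaries}\label{s: prelims}

The letters $C,c$ denote positive absolute constants that may change from line to line. We write $\|\cdot\|$ for the operator norm and $z\cdot\sigma=z_1\sigma_1+z_2\sigma_2+z_3\sigma_3$ for a combination of the Pauli matrices.

\subsection{Parameters}

Let $L\coloneqq\lceil\log n\rceil$, let $J$ be the least positive integer with $L^{J^2}\ge n$, and put
$$
g\coloneqq L^J,\qquad\beta\coloneqq g^{-30},\qquad M\coloneqq\lfloor\beta^3n\rfloor,\qquad D\coloneqq\lfloor\beta^3M/2\rfloor.
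$$
Then $J\le L$, $g^J\ge n$ and $\log g\le2\sqrt{\log n\log\log n}$. We freely use that $g$ exceeds any fixed power of $L$, and that $n$ exceeds any fixed power of $g$. For $1\le j\le J$, set
$$
\omega_j\coloneqq L^{5j},\qquad t_j\coloneqq L^4\omega_j^2,\qquad k_j\coloneqq\lceil nt_j/t\rceil,\qquad\text{where }t\coloneqq2t_J.
$$
Thus $\omega\coloneqq\omega_J=g^5$, $t\le g^{11}$ and $k_J=\lceil n/2\rceil$. The exponents have not been optimized.

\subsection{Log-concave measures}

\begin{lemma}[Standard facts]\label{lem: standard}
Let $\nu$ have density proportional to $e^{-W}$ on $\R^M$ or on a closed ball in $\R^M$, where $W$ is smooth, $\nabla^2W\succeq Q/2$ and $Q\succeq I$.
\begin{enumerate}[(i)]
\item $\Var_\nu F\le2\E_\nu\ip{Q^{-1}\nabla F}{\nabla F}$ for every Lipschitz function $F$.
\item If $a_0$ minimizes $W$ on its domain, then $\nu\{|a-a_0|>10\sqrt M\}\le e^{-10M}$.
\item If the domain is $\R^M$ and $\|\nabla^2W-Q\|\le\eta\le1/2$ everywhere, then $\nu$ is the image of the standard normal law under a Lipschitz map $\tau$ with $\|\nabla\tau-Q^{-1/2}\|\le C\eta$.
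\end{enumerate}
\end{lemma}

Part (i) is the Brascamp--Lieb inequality \cite{BL}. For (ii), integration by parts gives $\E|a-a_0|^2\le2\E\ip{\nabla W(a)}{a-a_0}\le2M$, and one applies Gaussian concentration for strongly log-concave measures \cite{Ledoux}. Part (iii) follows from Caffarelli's theorem \cite{Caffarelli}: the Brenier map from $e^{-U}$ to $e^{-W}$ is $\sqrt{\alpha/\kappa}$-Lipschitz if $\nabla^2U\preceq\alpha I$ and $\nabla^2W\succeq\kappa I$. Apply it to the map and its inverse in the coordinates $Q^{1/2}a$, and recall that the Jacobian of a Brenier map is positive semidefinite.

Our posterior distributions will not be log-concave. The following variant of an argument of Maurey \cite{Maurey} needs a midpoint inequality only for endpoints in a given set.

\begin{lemma}[Concentration on a set]\label{lem: PL}
Let $\pi(x,y)$ be a positive probability density on a product of two Euclidean spaces. Let $\GG$ be a Borel set on which $y$ is bounded, with $\pi(\GG)\ge n^{-10}$. Let $\kappa>0$ and $K\ge L$. Suppose that any two points of $\GG$ satisfy
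$$
\log\pi\Big(\frac{x+x'}2,\frac{y+y'}2\Big)\ge\frac{\log\pi(x,y)+\log\pi(x',y')}2+\frac{|y-y'|^2}{\kappa}-K.
$$
Then there is a vector $\mu$ such that, for every orthogonal projection $\Pi$ and every $u\ge0$,
$$
\pi\big(\GG\cap\{|\Pi(y-\mu)|^2>C\kappa(K+\rank\Pi+u)\}\big)\le e^{-u}.
$$
\end{lemma}

\begin{proof}
Let $\mu$ be the mean of $y$ conditioned on $\GG$. Since $\frac12\ip{v}{y-y'}-|y-y'|^2/\kappa\le\kappa|v|^2/16$, the Pr\'ekopa--Leindler inequality gives
$$
\int_\GG e^{\ip{v}{y-\mu}}d\pi\cdot\int_\GG e^{-\ip{v}{y-\mu}}d\pi\le\exp(\kappa|v|^2/8+2K).
$$
The second integral is at least $\pi(\GG)$ by Jensen's inequality, so the first is at most $\exp(\kappa|v|^2/8+12K)$. Apply Markov's inequality in each direction of a $1/2$-net of the unit sphere in the range of $\Pi$. Such a net can be chosen with at most $5^{\rank\Pi}$ points.
\end{proof}

\subsection{Gaussian matrices}

\begin{lemma}\label{lem: matrices}
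Let $M\le N\le3n$ and $m\le\beta^3N$. Let $\Gamma$ be an $N\times m$ matrix with independent $N(0,1/N)$ entries. The following hold with probability $1-o(1)$.
\begin{enumerate}[(i)]
\item The singular values of $\Gamma$ lie in $[0.9,1.1]$. For every unit vector $u$, the vector $\Gamma u$ is within Euclidean distance $\beta$ of the cube $[-L/\sqrt N,L/\sqrt N]^N$.
\item Let $N=3n$ and $m=M$, and split $\sqrt t\,\Gamma$ into blocks $G_1,\dots,G_n$ of size $3\times M$. For every $j$, every set $S\subset[n]$ of size $k_j$ and all unit vectors $z_k\in\R^3$, we have $\sum_{k\in S}G_k^\tran G_k\preceq CL^2t_jI$, and the matrix $\sum_{k\in S}G_k^\tran z_kz_k^\tran G_k$ has fewer than $L^2$ eigenvalues below $ct_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The bound on the singular values is standard; see \cite[Chapter~4]{Vbook}. For fixed $u$, the distance from $\Gamma u$ to the cube has median zero. By Gaussian concentration it exceeds $\beta/2$ with probability at most $e^{-\beta^2N/8}$. Take a union bound over a $\beta/4$-net of the sphere of size at most $e^{L\beta^3N}$.

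(ii) By (i), every unit vector $u$ satisfies $\sum_{k\in S}|G_ku|^2\le2t(k_jL^2/n+\beta^2)\le CL^2t_j$.

For the second claim, fix an isometry $O:\R^{L^2}\to\R^M$. The third singular value of the $3\times L^2$ matrix $G_kO$ is below $\frac12L\sqrt{t/(3n)}$ with probability at most $e^{-cL^2}$. The probability that this happens for at least $k_1/2$ indices is at most $(ne^{-cL^2})^{k_1/2}\le e^{-k_1}$. Since $k_1\ge ng^{-11}\gg L^3M$, we can take a union bound over a $1/n$-net of isometries in the operator norm, of size at most $(3n)^{L^2M}$. Passing to a net point changes $G_kO$ by at most $1.1\sqrt t/n$. Hence every isometry $O$ satisfies
$$
\sum_{k\in S}|O^\tran G_k^\tran z_k|^2\ge\frac{k_j}2\cdot\frac{cL^2t}{n}\ge\frac c2L^2t_j.
$$
Let the columns of $O$ be eigenvectors for the $L^2$ smallest eigenvalues.
\end{proof}

\section{A time lock}\label{s: lock}

\subsection{The ensemble}

We generate the state through a Markov chain $\theta\to y\to a\to\rho_a$.

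Let $\theta$ be standard normal in $\R^D$. Identify $\C^D$ with $\R^{2D}$ and define
$$
\Phi_0(\theta)\coloneqq\theta,\qquad\Phi_l(\theta)\coloneqq g^3\big(e^{\iu\theta_i/p_l}\big)_{i\le D},\qquad p_l\coloneqq g^{3-l},\qquad 1\le l\le J.
$$
Let $y=(y_1,\dots,y_J)\in\R^{2DJ}$, where $y_l\coloneqq\Phi_l(\theta)+\xi_l$. The real coordinates of the noise $\xi$ are independent of each other and of $\theta$. They have density proportional to $e^{-h(x)}$, where $h(x)\coloneqq\sqrt{1+x^2}$. We write $y^j\coloneqq(y_1,\dots,y_j,0,\dots,0)$ and regard $\R^{2Dj}$ as the subspace of such vectors.

Let $V$ be an $M\times2D$ matrix as in Lemma~\ref{lem: matrices}(i), and let $\VV y\coloneqq(Vy_1,\dots,Vy_J)$. For $b\in\R^{JM}$ and $a\in\R^M$, put
$$
F_b(a)\coloneqq\sum_{l=1}^J\sum_{q=1}^Mb_{l,q}\cos(\omega_la_q).
$$
Let $\gamma_b$ be the probability measure with density proportional to $\exp(F_b(a)-|a|^2/2)$. Given $(\theta,y)$, we draw $a$ from $\gamma_{\VV y}$. We will use the bounds
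\begin{equation}\label{eq: F}
|\nabla F_v|\le2\omega|v|,\qquad\|\nabla^2F_v\|\le2\omega^2\|v\|_\infty,
\end{equation}
in which $\omega$ can be replaced by $\omega_j$ if $v$ vanishes at all levels $l>j$.

Finally, take $G_1,\dots,G_n$ from a matrix that satisfies both parts of Lemma~\ref{lem: matrices}, and set
$$
\rho_a\coloneqq\bigotimes_{k=1}^n\frac{I+r(G_ka)\cdot\sigma}2,\qquad r(x)\coloneqq\tfrac14(\sin x_1,\sin x_2,\sin x_3).
$$
Since $|r|\le1/2$, the factors have eigenvalues in $[1/4,3/4]$.

Let $\BB\coloneqq[-\beta,\beta]^{JM}$ and $\YY\coloneqq\{y:\|\VV y\|_\infty\le\beta/2\}$. The set $\YY$ is convex and closed under $y\mapsto y^j$. We can choose $V$ so that, in addition,
\begin{equation}\label{eq: typical}
\P\big\{\|\theta\|_\infty\le L,\ \|\xi\|_\infty\le20L,\ y\in\YY\big\}\ge1-n^{-9}.
\end{equation}
Indeed, the first two conditions fail with probability at most $n^{-10}$. When they hold, $|y_l|\le2g^3\sqrt D$, so for Gaussian $V$ the entries of $Vy_l$ have standard deviation at most $2g^{-12}\beta$. Thus \eqref{eq: typical} holds for most $V$, by Fubini's theorem and Markov's inequality.

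\subsection{Records}

Fix a deterministic local protocol on one copy. Its POVM elements are positive multiples of matrices $I+z\cdot\sigma$ with $|z|=1$. So a record $R$, in which a set $S$ of qubits has been measured, has probability
$$
p(R\mid a)=w(R)\prod_{k\in S}\big(1+\ip{z_k}{r(G_ka)}\big),
$$
where $S$, the unit vectors $z_k$ and the weight $w(R)>0$ are determined by $R$. Define the log-likelihoods
$$
\ell_R(b)\coloneqq\log\int p(R\mid a)\,d\gamma_b(a),\qquad\lambda_R(y)\coloneqq\ell_R(\VV y).
$$
Let $\nu_{R,b}$ be the posterior law of $a$, proportional to $p(R\mid a)\,d\gamma_b(a)$.

Let $R_j$ be the record of the first $k_j$ measurements, and let $R_0$ be the empty record. Call $R_j$ {\em good} if there is an orthogonal projection $P_j=P_j(R_j)$ in $\R^{2Dj}$ of rank at most $g^{11}$ such that, everywhere on $\YY$,
\begin{align}
\nabla^2(\lambda_{R_j}-\lambda_{R_{j-1}})&\preceq g^{-3}I,\label{eq: concave}\\
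\nabla^2\lambda_{R_j}[u,u]&\le-\tfrac18\big(|u|^2-|P_ju|^2\big)+g^{-3}|u|^2\quad\text{for all }u\in\R^{2Dj}.\label{eq: visible}
\end{align}
The empty record counts as good, with $P_0=0$.

\begin{proposition}[Time lock]\label{prop: lock}
\quad
\begin{enumerate}[(i)]
\item For $0\le j\le J$, every record $R_j$ and every $y\in\YY$, we have $|\lambda_{R_j}(y)-\lambda_{R_j}(y^j)|\le1$.
\item Conditionally on any $y\in\YY$, all of $R_1,\dots,R_J$ are good with probability at least $1-n^{-9}$.
\end{enumerate}
\end{proposition}

So after $k_j$ measurements the levels above $j$ are still hidden, while the other levels have been read in all but a few directions.

\begin{proof}
{\em Step 1. High frequencies are invisible.}
Part (i) is trivial for $j=0$ and $j=J$. Otherwise, let $b\coloneqq\VV y$ and $b^j\coloneqq\VV y^j$. Let $R$ be either $R_j$ or the empty record, and let $f$ be the density of $\nu_{R,b^j}$. It extends to an entire function. The identity $\sin(x+\iu u)=\sin x\cosh u+\iu\cos x\sinh u$ yields
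$$
\big|1+z\cdot r(x+\iu u)\big|\le\big(1+z\cdot r(x)\big)e^{C|u|^2},\qquad x,u\in\R^3,\ |z|=1.
$$
Similarly, $\operatorname{Re}F_{b^j}(a+\iu u)\le F_{b^j}(a)+2\omega_j^2|u|^2$ if $\|u\|_\infty\le1/\omega_j$. For such $u\in\R^M$, Lemma~\ref{lem: matrices}(ii) gives
$$
|f(a+\iu u)|\le f(a)\exp(CL^2t_j|u|^2).
$$
For $m\in\Z^M$, shift the contour of integration by $\iu u$, where $u_q\coloneqq\operatorname{sign}(m_q)/(L\sqrt{t_j})$. Since $\omega_{j+1}=L^3\sqrt{t_j}$, we obtain
\begin{equation}\label{eq: Fourier}
\Big|\int e^{\iu\omega_{j+1}\ip ma}f(a)\,da\Big|\le e^{-(L^2-C)\|m\|_1}.
\end{equation}
The sum of these bounds over $m\ne0$ is at most $1/n$.

Now $\exp(F_b(a)-F_{b^j}(a))=\prod_q\chi_q(a_q)$, where the $\chi_q$ are smooth positive functions of period $2\pi/\omega_{j+1}$. By positivity, their Fourier coefficients are bounded in modulus by $\widehat\chi_q(0)$. Expanding and using \eqref{eq: Fourier}, we see that $\int\prod_q\chi_q(a_q)f(a)\,da$ equals $\prod_q\widehat\chi_q(0)$ up to a factor in $[1-1/n,1+1/n]$. The ratio of this integral for $R_j$ to the one for the empty record is $\exp(\ell_{R_j}(b)-\ell_{R_j}(b^j))$. This proves (i).

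\medskip

{\em Step 2. The posterior is nearly Gaussian.}
Call a record $R$ {\em regular} if $\nu_{R,0}\{|a|>10\sqrt M\}\le e^{-10M}$. We have $\gamma_0\{|a|>10\sqrt M\}\le e^{-40M}$, and tilting any probability measure by $e^{F_b}$ with $b\in\BB$ changes its density by a factor at most $e^M$. So the empty record is regular. By Markov's inequality, under any $b\in\BB$ each $R_j$ is regular with probability at least $1-e^{-M}$.

Fix a regular record. The potential $W(a)\coloneqq|a|^2/2-\log p(R\mid a)$ of $\nu_{R,0}$ has Hessian
$$
Q\coloneqq I+\frac1{16}\sum_{k\in S}G_k^\tran z_kz_k^\tran G_k
$$
at the origin. Put $\eta\coloneqq g^{-20}=\beta\omega^2$. For $|a|\le60\sqrt M$ and a unit vector $u$, Lemma~\ref{lem: matrices}(i) gives
\begin{align*}
\big|(\nabla^2W(a)-Q)[u,u]\big|&\le C\sum_{k=1}^n\min(|G_ka|,1)\,|G_ku|^2
\le Ct\beta^2+\frac{CtL^2}n\sum_{k=1}^n|G_ka|\\
&\le Ct\beta^2+Ct^{3/2}L^2\sqrt{M/n}\le\eta.
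\end{align*}
Write $W$ as its second order Taylor polynomial at the origin plus a remainder. Multiply the remainder by a smooth radial cutoff that equals $1$ on the ball $B$ of radius $30\sqrt M$ and vanishes outside $2B$. This produces a potential $\widetilde W$ that agrees with $W$ on $B$ and satisfies $\|\nabla^2\widetilde W-Q\|\le C\eta$ on $\R^M$. Let $\widetilde\nu_b$ be the probability measure with potential $\widetilde W-F_b$. By \eqref{eq: F}, its Hessian is also within $C\eta$ of $Q$ for $b\in\BB$.

Let $a_0$ minimize $W$ on $B$. Regularity and Lemma~\ref{lem: standard}(ii), applied on $B$, force $|a_0|\le20\sqrt M$. Then $a_0$ minimizes $\widetilde W$ on $\R^M$, and the same lemma gives $\widetilde\nu_0(B^c)\le e^{-10M}$. Thus $\nu_{R,b}$ and $\widetilde\nu_b$ are proportional on $B$, and both have mass at most $e^{-9M}$ outside it. Since $|F_v|\le\sqrt{JM}\,|v|$,
\begin{equation}\label{eq: replace}
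\big|\Var_{\nu_{R,b}}F_v-\Var_{\widetilde\nu_b}F_v\big|\le e^{-M}|v|^2,\qquad b\in\BB.
\end{equation}

\medskip

{\em Step 3. The Hessian of the log-likelihood is nearly constant.}
By Lemma~\ref{lem: standard}(i) and \eqref{eq: F},
\begin{equation}\label{eq: crude}
\Var_{\widetilde\nu_b}F_v\le C\omega^2|v|^2.
\end{equation}
Let $X$ be standard normal in $\R^M$, and let $\tau_b$ be the map from Lemma~\ref{lem: standard}(iii) for $\widetilde\nu_b$. Then $\|\nabla\tau_b-\nabla\tau_0\|\le C\eta$ and $\|\nabla\tau_0\|\le2$. For a unit vector $u$, the derivative in $s\in[0,1]$ of the mean of $\ip ua$ under $\widetilde\nu_{sb}$ is the covariance of $\ip ua$ and $F_b$. This is at most $C\omega|b|\le\eta\sqrt M$ in modulus, so $|\E\tau_b(X)-\E\tau_0(X)|\le\eta\sqrt M$. The Gaussian Poincar\'e inequality, applied to each coordinate, now gives
$$
\E|\tau_b(X)-\tau_0(X)|^2\le C\eta^2M.
$$

Suppose that $|v|\le2$ and $\|v\|_\infty\le L/\sqrt M$. By \eqref{eq: F},
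$$
\big|\nabla(F_v\circ\tau_b-F_v\circ\tau_0)\big|\le C\eta\omega+\frac{C\omega^2L}{\sqrt M}\,|\tau_b-\tau_0|.
$$
By the Poincar\'e inequality again, the standard deviations of $F_v$ under $\widetilde\nu_b$ and $\widetilde\nu_0$ differ by at most $C\eta\omega^2L$. By \eqref{eq: crude}, the variances differ by at most $C\eta\omega^3L=CLg^{-5}$.

We apply this to $R$ and to the empty record in the identity
$$
\nabla^2\ell_R(b)[v,v]=\Var_{\nu_{R,b}}F_v-\Var_{\gamma_b}F_v.
$$
Let $A_R\coloneqq-\nabla^2\lambda_R(0)$; then $\|A_R\|\le C\omega^2$. By Lemma~\ref{lem: matrices}(i), applied at each level, for every unit vector $u\in\R^{2DJ}$ we can fix $u^\flat$ with $\|u^\flat\|_\infty\le L/\sqrt M$ and $|u^\flat-\VV u|\le\beta$. By \eqref{eq: crude}, exchanging $u^\flat$ and $\VV u$ changes the variances by at most $C\omega^2\beta$. Taking \eqref{eq: replace} into account, we conclude that for regular $R$,
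\begin{equation}\label{eq: stable}
\big|\nabla^2\ell_R(b)[v,v]+A_R[u,u]\big|\le g^{-4}\qquad\text{for all }b\in\BB,\ v\in\{\VV u,u^\flat\}.
\end{equation}

\medskip

{\em Step 4. New measurements cannot create convexity.}
Let $b^*\coloneqq\VV y$, where $y\in\YY$ is the true value, and let $\Delta\coloneqq\ell_{R_j}-\ell_{R_{j-1}}$. Since $e^{\Delta(b)}$ is the conditional probability of $R_j$ given $R_{j-1}$ under the parameter $b$,
$$
\E\exp\big(\Delta(b)-\Delta(b^*)\big)=1\qquad\text{for every fixed }b.
$$
Let $u$ range over a $1/n$-net of the unit sphere of $\R^{2DJ}$, of size at most $(3n)^{2DJ}$. Put $s\coloneqq\beta\sqrt M/(2L)$, so that $b^*\pm su^\flat\in\BB$. With probability at least $1-n^{-10}$, all these points satisfy $\Delta(b^*\pm su^\flat)-\Delta(b^*)\le20DJL$. If both records are regular, then adding the two inequalities and using Taylor's formula with \eqref{eq: stable} gives
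$$
-s^2\big((A_{R_j}-A_{R_{j-1}})[u,u]+2g^{-4}\big)\le40DJL.
$$
We have $DJL/s^2\le CL^4\beta$, and passing from the net to the sphere costs $C\omega^2/n$. Therefore, with probability at least $1-n^{-9}$, all the records are regular and
\begin{equation}\label{eq: monotone}
A_{R_j}\succeq A_{R_{j-1}}-3g^{-4}I,\qquad j=1,\dots,J.
\end{equation}
Together with \eqref{eq: stable}, this proves \eqref{eq: concave}.

\medskip

{\em Step 5. Low frequencies are visible.}
Assume the event of Step~4. Let $u\in\R^{2Dj}$ and $v\coloneqq\VV u$. For a standard normal variable $x$, the covariance matrix of $(\cos\omega_lx)_{l\le J}$ is $\frac12I+o(1)$ in operator norm. Hence $\Var_{\gamma_0}F_v\ge0.3|u|^2$.

By Lemma~\ref{lem: matrices}(ii), the matrix $Q$ of the record $R_j$ satisfies $Q^{-1}\preceq\Pi+(C/t_j)I$, where $\Pi$ is a projection of rank at most $L^2$. Lemma~\ref{lem: standard}(i) and \eqref{eq: F} give
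$$
\Var_{\widetilde\nu_0}F_v\le CL^{-4}|u|^2+2\E_{\widetilde\nu_0}|\Pi\nabla F_{\VV u}|^2.
$$
The last term is a positive semidefinite form in $u$. Its trace is at most $CL^2\omega^2$, because $u\mapsto\nabla F_{\VV u}(a)$ has norm at most $C\omega$ for every $a$. So the restriction of $A_{R_j}$ to $\R^{2Dj}$ has at most $CL^2\omega^2\le g^{11}$ eigenvalues below $1/8$. They are at least $-3Jg^{-4}$, by \eqref{eq: monotone} and $A_{R_0}=0$. Let $P_j$ project onto the span of their eigenvectors. Then \eqref{eq: stable} yields \eqref{eq: visible}.
\end{proof}

\section{Proof of Theorem~\ref{thm: ensemble}}\label{s: ensemble}

We use the pair $(\theta,\rho_a)$ from Section~\ref{s: lock}. Conditioning on the seed, we may assume that the protocol is deterministic. We will prove that
\begin{equation}\label{eq: g23}
\E\big|\theta-\E[\theta\mid R_J]\big|^2\le g^{23}.
\end{equation}

\medskip

{\em Step 1. The controlling events.}
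Let $\EE_0$ be the event in \eqref{eq: typical}, intersected with the event that all the records are good. By Proposition~\ref{prop: lock}, $\P(\EE_0)\ge1-2n^{-9}$. Define
$$
K_0\coloneqq g^{11},\qquad K_j\coloneqq L^5g^2K_{j-1}.
$$
Starting from $\mu_0\coloneqq0$, we will choose centers $\mu_j\in\R^{2Dj}$ that depend only on $R_j$. Call $i\le D$ {\em exceptional at level $j$} if the $i$-th complex coordinate of the $j$-th block of $y^j-\mu_j$ exceeds $g^{3/2}$ in modulus. Let $\EE_j$ be the part of $\EE_{j-1}$ on which
\begin{equation}\label{eq: events}
|P_j(y^j-\mu_j)|^2\le K_j\quad\text{and at most $K_j$ indices are exceptional at level $j$.}
\end{equation}
We claim that the centers can be chosen successively so that
\begin{equation}\label{eq: step}
\P(\EE_{j-1}\setminus\EE_j)\le6n^{-10}.
\end{equation}

Consider the auxiliary experiment in which $R_j$ is generated from $y^j$ instead of $y$. By Proposition~\ref{prop: lock}(i), on $\{y\in\YY\}$ the true law of $(\theta,y,R_j)$ is at most $e$ times the auxiliary law. In the auxiliary experiment, the conditional density of $(\theta,y^j)$ given $R_j$ is
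$$
\pi(\theta,y^j)\propto\exp\Big(-\frac{|\theta|^2}2-\sum_{l\le j}h\big(y_l-\Phi_l(\theta)\big)+\lambda_{R_j}(y^j)\Big),
$$
where $h$ is summed over the real coordinates. Fix a record such that $R_{j-1}$ and $R_j$ are good. Let $\GG$ be the set of all $(\theta,y^j)$ with
$$
y^j\in\YY,\qquad\max_{l\le j}\|y_l-\Phi_l(\theta)\|_\infty\le20L,\qquad|P_{j-1}(y^{j-1}-\mu_{j-1})|^2\le K_{j-1}.
$$
To prove \eqref{eq: step}, it suffices to find $\mu_j$ such that the part of $\GG$ where \eqref{eq: events} fails has $\pi$-measure at most $2n^{-10}$. We may thus assume that $\pi(\GG)\ge n^{-10}$. For all other records we put $\mu_j\coloneqq0$.

\medskip

{\em Step 2. A midpoint inequality.}
Take two points of $\GG$, with first components $\theta$ and $\theta'$. Write $\delta$ for the difference of any quantity at the two points, and let
$$
X^2\coloneqq\sum_{l=0}^{j-1}|\delta\Phi_l|^2,\qquad\Xi^2\coloneqq\sum_{l=1}^j|\delta\xi_l|^2.
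$$
Let $\zeta_l\coloneqq\frac12\big(\Phi_l(\theta)+\Phi_l(\theta')\big)-\Phi_l\big(\frac{\theta+\theta'}2\big)$. Its $i$-th complex coordinate has modulus
$$
g^3\Big(1-\cos\frac{\delta\theta_i}{2p_l}\Big)\le2g^3\min\big(|\delta\theta_i|/p_l,1\big)^2.
$$
Two elementary bounds, which we postpone to Lemma~\ref{lem: scales}, show that $\|\zeta_l\|_1\le CX^2/g$ and $|\delta\Phi_l|\le g|\delta\Phi_{l-1}|$ for $1\le l\le j$. The second of them and the triangle inequality give
\begin{equation}\label{eq: compare}
|\delta y^j|^2\le2g^2X^2+2\Xi^2,\qquad X^2\le|\delta\theta|^2+2|\delta y^{j-1}|^2+2\Xi^2.
\end{equation}

By the {\em gain} of a function we mean its value at the midpoint minus the average of its values at the two points. We bound the gains of the three terms of $\log\pi$. The Gaussian term gains $|\delta\theta|^2/8$.

At the midpoint, the noise equals $\frac12(\xi_l+\xi_l')+\zeta_l$. The function $h$ is $1$-Lipschitz, and $h''\ge cL^{-3}$ on $[-20L,20L]$. So the noise term gains at least $cL^{-3}\Xi^2-CJX^2/g$.

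By Proposition~\ref{prop: lock}(i), the term $\lambda_{R_j}(y^j)$ differs by at most $1$ on $\YY$ from
$$
(\lambda_{R_j}-\lambda_{R_{j-1}})(y^j)+\lambda_{R_{j-1}}(y^{j-1}).
$$
Apply \eqref{eq: concave} to the first summand, and \eqref{eq: visible} for $R_{j-1}$ to the second. Since $\YY$ is convex and $|P_{j-1}\delta y^{j-1}|^2\le4K_{j-1}$, the likelihood term gains at least
$$
\tfrac1{64}|\delta y^{j-1}|^2-g^{-3}|\delta y^j|^2-K_{j-1}.
$$

Adding these bounds and using \eqref{eq: compare}, we find that the gain of $\log\pi$ is at least
$$
\Big(\frac c{L^3}-\frac{CJ}g\Big)(X^2+\Xi^2)-K_{j-1}\ge\frac{|\delta y^j|^2}{g^2L^4}-K_{j-1}.
$$

\medskip

{\em Step 3. Closing the recursion.}
Apply Lemma~\ref{lem: PL} with $\kappa=g^2L^4$ and $K=K_{j-1}$, and let $\mu_j$ be the resulting center. Take first $\Pi=P_j$ and $u=10L$. Outside a subset of $\GG$ of measure at most $n^{-10}$, we get
$$
|P_j(y^j-\mu_j)|^2\le Cg^2L^4K_{j-1}\le K_j.
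$$
Next, if $K_j\le D$, let $\Pi$ be the projection onto $K_j$ complex coordinates of the $j$-th block, and let $u=(K_j+10)L$. There are at most $e^{LK_j}$ such projections. Outside another subset of measure at most $n^{-10}$, all of them satisfy
$$
|\Pi(y^j-\mu_j)|^2\le Cg^2L^5K_j<g^3K_j.
$$
So there cannot be $K_j$ exceptional indices. This proves \eqref{eq: step}, and hence $\P(\EE_J)\ge1-n^{-8}$.

\medskip

{\em Step 4. Combining the scales.}
Let $(\theta,y)$ and $(\theta',y')$ be conditionally independent samples from the true posterior given $R_J$. Each has the original joint law with $R_J$, and the left side of \eqref{eq: g23} equals $\frac12\E|\delta\theta|^2$. By the Cauchy--Schwarz inequality, the event that $\EE_J$ fails for one of the samples contributes at most $CDn^{-4}\le1$.

Suppose that $\EE_J$ holds for both samples, and fix $i$. Then $|\delta\theta_i|\le2L\le p_1$. Either $|\delta\theta_i|\le p_J\le g^3/n$, or $p_{l+1}<|\delta\theta_i|\le p_l$ for some $1\le l<J$. In the second case, the $i$-th coordinate of $\delta\Phi_l$ has modulus at least $g^2/2$. Then that of $\delta y_l$ exceeds $2g^{3/2}$, so $i$ is exceptional at level $l$ for one of the samples. Since $K_lp_l^2=g^{17}L^{5l}\le g^{22}$, we obtain
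$$
|\delta\theta|^2\le\frac{Dg^6}{n^2}+\sum_{l=1}^{J-1}2K_lp_l^2\le1+2Jg^{22}.
$$
This proves \eqref{eq: g23} and the theorem. \qed

\medskip

It remains to check the two bounds used in Step~2.

\begin{lemma}[Comparing scales]\label{lem: scales}
For $x\in\R$, let $d_0\coloneqq|x|$ and $d_l\coloneqq g^3|e^{\iu x/p_l}-1|$ for $l\ge1$. Then, for every $l\ge1$,
$$
d_l\le gd_{l-1}\qquad\text{and}\qquad\min(|x|/p_l,1)\le2g^{-2}\max_{m<l}d_m.
$$
\end{lemma}

\begin{proof}
The first bound is clear for $l=1$. For $l\ge2$ it follows from $|z^g-1|\le g|z-1|$ on the unit circle, since $g$ is an integer.

Put $u_l\coloneqq|x|/p_l$. As $u_1=g^{-2}d_0$, the second bound holds if $l=1$ or $u_1>1$. Otherwise, let $m$ be the largest index in $[1,l-1]$ with $u_m\le1$. Then $d_m\ge g^3u_m/2$ and $\min(u_l,1)\le u_{m+1}=gu_m$.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}}\label{s: main}

{\em Step 1. From the ensemble to pure states.}
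Let $s\coloneqq2\sqrt\e$ and $f_i\coloneqq e^{\iu s\theta_i}$ for $i\le D$. Let $\Psi$ be a random linear map from the span of $1,f_1,\dots,f_D$ to $(\C^2)^{\otimes n}$ whose values are jointly circularly symmetric Gaussian, with covariance
$$
\E_\Psi\,(\Psi f)(\Psi f')^*=\E\big[f\,\overline{f'}\,\rho_a\big].
$$
Such a map exists because the right side is a positive semidefinite kernel. We claim that some realization satisfies
\begin{equation}\label{eq: embedding}
0.9\E|f|^2\le|\Psi f|^2\le1.1\E|f|^2,\qquad\ip{\Psi f}{E\Psi f}\le C\E\big[|f|^2\tr(E\rho_a)\big]
\end{equation}
for all $i$, all $f\in\operatorname{span}\{1,f_i\}$, and all operators $E=\bigotimes_{k\in S}(I+z_k\cdot\sigma)\otimes I$ with $|S|=\lceil n/2\rceil$ and $|z_k|=1$.

Round each $z_k$ to a point $z_k'$ of a $1/n$-net of the sphere, and form $E'$ from the factors $(1+1/n)I+z_k'\cdot\sigma$. Then $E\preceq E'$. Since $|r|\le1/2$, we also have $\tr(E'\rho_a)\le e^3\tr(E\rho_a)$. There are at most $(Cn)^{3n}$ such operators $E'$, and we add the identity to their list.

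Fix $E'$ and $f$. The Gaussian vector $(E')^{1/2}\Psi f$ has covariance
$$
\Sigma=\E\big[|f|^2(E')^{1/2}\rho_a(E')^{1/2}\big].
$$
The factors of $\rho_a$ outside $S$ have norm at most $3/4$, so $\|\Sigma\|\le(3/4)^{\lfloor n/2\rfloor}\tr\Sigma$. By concentration of Euclidean functions (see \cite[Theorem~1.2]{V}), $\ip{\Psi f}{E'\Psi f}$ is within one percent of $\tr\Sigma$, except with probability $2\exp(-c(4/3)^{n/2})$.

Both quantities are Hermitian forms in $f\in\operatorname{span}\{1,f_i\}$. Let $e_1,e_2$ be an orthonormal basis for the second. If the forms agree within one percent at $e_1$, $e_2$, $e_1+e_2$ and $e_1+\iu e_2$, then they agree within ten percent everywhere. A union bound over these vectors, $i$ and $E'$ proves the claim.

Fix such a realization, and let $\psi$ and $\varphi_i$ be the unit vectors in the directions of $\Psi1$ and $\Psi f_i$. Since $\theta_i$ is standard normal and $\e\le1/2$,
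\begin{equation}\label{eq: far}
1-|\ip\psi{\varphi_i}|^2=\min_{w\in\C}\frac{|\Psi(f_i-w)|^2}{|\Psi f_i|^2}\ge\frac{0.9}{1.1}\big(1-e^{-4\e}\big)>\e.
\end{equation}

\medskip

{\em Step 2. One copy.}
For a local protocol on one copy, let $P$ and $Q_i$ be the laws of its transcript on $\psi$ and on $\varphi_i$. Let $H^2(P,Q_i)\coloneqq\frac12\sum(\sqrt P-\sqrt{Q_i})^2$. We claim that
\begin{equation}\label{eq: one copy}
\sum_{i=1}^DH^2(P,Q_i)\le C\e g^{23}.
\end{equation}
Including the seed in the transcript and averaging over it, we may assume that the protocol is deterministic. We may also assume that it measures every qubit.

Let $E_R$ be the POVM element of the record $R=R_J$. Given $R$, the rest of the protocol is a POVM $(N_{R,x})_x$ on the remaining qubits. Put $\widehat\theta\coloneqq\E[\theta\mid R]$, computed for the ensemble, and $w_{i,R}\coloneqq e^{\iu s\widehat\theta_i}$. Since $|w_{i,R}|=1$, the triangle inequality and \eqref{eq: embedding} give
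\begin{align*}
\sum_{R,x}\Big(\big|N_{R,x}^{1/2}E_R^{1/2}\Psi f_i\big|-\big|N_{R,x}^{1/2}E_R^{1/2}\Psi1\big|\Big)^2
&\le\sum_R\big|E_R^{1/2}\Psi(f_i-w_{i,R})\big|^2\\
&\le C\sum_R\E\big[|f_i-w_{i,R}|^2\tr(E_R\rho_a)\big]\\
&\le Cs^2\E(\theta_i-\widehat\theta_i)^2.
\end{align*}
The left side is the squared distance between the vectors $|\Psi f_i|\sqrt{Q_i}$ and $|\Psi1|\sqrt P$. Normalizing them increases it by at most a factor $4/|\Psi1|^2\le5$. Summing over $i$ and using \eqref{eq: g23}, we get \eqref{eq: one copy}.

\medskip

{\em Step 3. Many copies.}
Consider a local protocol on $T$ copies that accepts $\psi$ with probability at least $2/3$, and each $\varphi_i$ with probability at most $1/3$. By \eqref{eq: far}, every certification protocol has this property. We may assume that it measures all $nT$ qubits.

Fix $i$ and run the protocol on $\psi^{\otimes T}$. Let $E_m(k)$ be the POVM element observed on the $m$-th copy during the first $k$ steps, and set
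$$
Y_m(k)\coloneqq\bigg(\frac{\ip{\varphi_i}{E_m(k)\varphi_i}}{\ip\psi{E_m(k)\psi}}\bigg)^{1/2}.
$$
Each $Y_m^2$ is a likelihood ratio and hence a nonnegative supermartingale. Only one of these processes moves at each step. Their product is the likelihood ratio of $\varphi_i^{\otimes T}$ to $\psi^{\otimes T}$.

The number $H_{i,m}\coloneqq1-\E Y_m(nT)$ is the squared Hellinger distance between two transcripts: the one on $\psi^{\otimes T}$, and the one in which only the $m$-th copy is replaced by $\varphi_i$. In both, the other copies equal $\psi$ and can be simulated with the seed. This gives a local protocol on one copy, which does not depend on $i$. So \eqref{eq: one copy} yields $\sum_iH_{i,m}\le C\e g^{23}$ for every $m$.

By Lemma~\ref{lem: martingale} below, the final likelihood ratio is at least $0.81$, except with probability $C\sum_mH_{i,m}$. Therefore
$$
\frac13\ge0.81\Big(\frac23-C\sum_mH_{i,m}\Big),
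$$
and so $\sum_mH_{i,m}\ge c$. Summing over $i$ gives $cD\le CT\e g^{23}$. Since $D\ge ng^{-180}/4$, we conclude that $T\ge n/(g^{204}\e)$. Theorem~\ref{thm: main} follows. \qed

\medskip

The following lemma plays the role of the maximal and martingale inequalities of \cite{V}. Bounds of this kind are classical in the theory of Hellinger processes \cite{JS}.

\begin{lemma}[A product of supermartingales]\label{lem: martingale}
Let $Y_1,\dots,Y_T$ be nonnegative processes on $\{0,\dots,N\}$ that start at $1$ and whose squares are supermartingales. Suppose that at each step only one of them moves, and that its index is determined by the past. Let $Y\coloneqq\prod_mY_m$ and $H\coloneqq\sum_m(1-\E Y_m(N))$. Then $\P\{Y(N)\le0.9\}\le CH$.
\end{lemma}

\begin{proof}
The processes $Y_m$ and $Y^2$ are supermartingales as well. Let $\tau$ be the first time at which $Y\notin(0.9,2)$ or $Y_m<1/2$ for some $m$, and put $\tau\coloneqq N$ if there is no such time. Optional stopping gives
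$$
\E(1-Y_m(\tau))^2\le2\big(1-\E Y_m(\tau)\big)\le2\big(1-\E Y_m(N)\big).
$$
Hence $\min_mY_m(\tau)<1/2$ with probability at most $8H$.

Before time $\tau$, the product of any $T-1$ of the factors is at most $4$. So the conditional expected decrease of $Y$ in one step is at most four times that of the moving factor. Summing over the steps gives $1-\E Y(\tau)\le4H$, and thus $\E(1-Y(\tau))^2\le8H$. It follows that $Y(\tau)\notin(0.9,2)$ with probability at most $800H$. Outside these two events, $\tau=N$ and $Y(N)>0.9$.
\end{proof}

\section{Applications}\label{s: applications}

We finish with a quantitative form of Corollary~\ref{cor: gap}.

\begin{corollary}[The worst-case gap]
Over the pure states of $n$ qubits,
$$
\frac1n\le\inf_\psi\nu(\psi)\le\frac{2\Lambda_n}n.
$$
\end{corollary}

\begin{proof}
The one-copy test of \cite{GHO} accepts $\psi$ with certainty and rejects $\rho$ with probability at least $(1-\ip\psi{\rho\psi})/n$. This is the lower bound.

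For the upper bound, take $\psi$ from Theorem~\ref{thm: main} with $\e=1/2$, and consider a verification test with gap $\nu>0$. Run it on $T=\lceil3/\nu\rceil\le4/\nu$ copies, and accept if every run accepts. A state of fidelity at most $1/2$ is then accepted with probability at most $e^{-3/2}<1/3$. Hence $4/\nu\ge2n/\Lambda_n$.
\end{proof}

\end{document}
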